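\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\Hel}{\mathsf H}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Density expansions in exponentially high dimensions]{Optimal Edgeworth and saddlepoint expansions for densities in exponentially high dimensions}
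\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the normalized sum of $n$ i.i.d.\ isotropic random vectors in $\R^d$ that satisfy a Poincar\'e inequality. From the cumulants of order at most $L+1$ we construct an explicit positive approximation to its law, equal to the Gaussian density times the exponential of a polynomial. We prove that its Hellinger error is at most $\sqrt d\,(CL/n)^{L/2}$ for every $d$ and every $L\le n/C$. The constant $C$ depends only on the Poincar\'e constant, and so it is universal for log-concave vectors. No density, smoothness or Fourier condition is assumed.

A matching lower bound shows that no approximation based on the same cumulants does better, up to the value of $C$. Thus order $L$ gives a local limit theorem with vanishing relative error for $d=o(n^L)$, and optimal truncation gives an exponentially small error for $d\le e^{cn}$. Both ranges are sharp. The relative error is controlled outside a set of small probability, and we show that such a set is unavoidable. The results extend to non-identically distributed summands, hold uniformly over all exponential tilts of a log-concave law, and yield a sharp moment matching theorem in total variation.
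\end{abstract}

\maketitle

\section{Introduction}

Saddlepoint and Edgeworth expansions approximate the density of a sum of $n$ independent vectors in $\R^d$ by an expression built from cumulants. For fixed $d$ the theory is classical \cite{Dan,BR}, and it includes expansions in total variation \cite{BC} and in entropy \cite{BCG}. When $d$ grows, the basic questions are how large $d$ may be, and how much further each additional term allows it to grow.

Tang and Reid \cite{TR} bounded the relative error of the saddlepoint approximation by $O(d^4/n)$. Katsevich \cite{Kat} improved this to $O(d^2/n)$, verified the hypotheses for log-concave laws, and argued that the first Edgeworth correction should be placed in the exponent. For real Laplace integrals, expanding the logarithm extends the range to $d^{L+1}=o(n^L)$ \cite{KK}. All of these results stop below $d=n$. We show that, under a Poincar\'e inequality, an exponentiated expansion gains a full factor of $n$ in the dimension with each order, until the dimension is exponential in $n$.

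Our \emph{first main result} is Theorem~\ref{thm:main}. In the i.i.d.\ case it says the following. Let $\mu$ be the law of the normalized sum and $\gamma$ the standard Gaussian density. There is an explicit polynomial $\Psi_L$ of degree at most $2L$, determined by the cumulants of order at most $L+1$, such that
\begin{equation}\label{intro}
\Hel\big(\mu,\gamma e^{\Psi_L}\big)\le \sqrt d\,\Big(\frac{CL}{n}\Big)^{L/2},\qquad d\ge1,\quad 1\le L\le n/C.
\end{equation}
Here $\Hel$ is the Hellinger distance and $C$ depends only on the Poincar\'e constant. By the recently proved Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL,SZ}, $C$ is universal for log-concave summands. From \eqref{intro} we obtain a local limit theorem and a saddlepoint formula with relative error, valid outside a set of small probability, for $d$ up to $e^{cn}$. We also find that two sums with the same first $L+1$ moments are close in total variation when $d=o(n^L)$, even if both are far from Gaussian.

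Our \emph{second main result}, Theorem~\ref{thm:sharp}, shows that these statements are the right ones. The bound \eqref{intro} is optimal simultaneously in $d$, $n$ and $L$, among all approximations that use the same cumulants. For $d\gg2^n$ the sum can be almost entirely singular. Finally, once $d$ exceeds a multiple of $n^2\log n$, no fixed number of cumulants determines the density at the mean, even for log-concave laws. So the bounds of \cite{Kat}, which hold at every point of a region, must give way in this range to bounds with an exceptional set.

The closest earlier work concerns approximation by the Gaussian law itself, which is the case $L=1$. Entropic rates under a Poincar\'e inequality go back to \cite{JB,ABBN} in dimension one. Following \cite{CFP,EMZ}, Maitre \cite{Mai1,Mai2} obtained the entropic rate $d/n$ for log-concave vectors and a dimension-free entropy contraction under a Poincar\'e inequality. We claim no novelty for $L=1$ in the log-concave case. Fathi \cite{Fat} treated summands whose first $L+1$ moments are Gaussian. He obtained the rate $\sqrt d\,n^{-L/2}$ for smooth test functions, and corresponding entropic bounds after Gaussian smoothing, and noted that his method misses the expected rates without smoothing. Edgeworth expansions in high dimension are also known for special classes of sets, such as balls and rectangles \cite{Zhi,Koi}; these do not approximate the density.

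The main new step is Proposition~\ref{prop:key}. It shows that the score of the sum is within $(CL/n)^{L/2}$ of a polynomial of degree $L$, in each direction and in any dimension. Its proof is a two-index recursion that combines the Hoeffding decomposition with projections onto polynomials. It can be viewed as an all-order version of the projection method of Johnson and Barron \cite{JB}. We compute the polynomial by score matching \cite{Hyv}, and pass from the score to a density by the variational likelihood bound used for diffusion models \cite{SDME,HLC}.

Section~\ref{sec:setting} defines the approximation, and Section~\ref{sec:main} proves the error bound. Consequences and lower bounds are given in Sections~\ref{sec:cons} and~\ref{sec:sharp}. The appendix contains the estimates for Appell polynomials and cumulants.

\section{Notation and problem setting}\label{sec:setting}

We write $|T|$ for the Euclidean (Hilbert--Schmidt) norm of a vector or tensor, and $\|F\|=(\E|F|^2)^{1/2}$ if $F$ is random. The space of polynomials on $\R^d$ of degree at most $k$ is $\cP_k$. The class $\cA$ consists of the smooth functions whose derivatives of all orders grow at most polynomially. Throughout, $Z$ is a standard Gaussian vector independent of everything else.

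For finite measures put $\Hel(\mu,\nu)^2=\int(\sqrt{\dd\mu}-\sqrt{\dd\nu})^2$, and let $\|\mu-\nu\|_1$ be the total variation norm. We identify densities with measures. For measures of mass at most one,
\[
\Hel(\mu,\nu)^2\le\|\mu-\nu\|_1\le2\Hel(\mu,\nu).
\]

Let $X_1,\dots,X_n$ be independent centered random vectors in $\R^d$, with covariances $\Sigma_j=\sigma_j^2$, $\sigma_j\succeq0$. Let $\mu$ be the law of $S=X_1+\dots+X_n$.

\begin{assumption}\label{ass}
For some $\e>0$ and $K\ge1$:
\begin{enumerate}
\item $\sum_j\Sigma_j=I_d$, and $\Sigma_j\preceq\e I_d$ for every $j$;
\item $\Var f(X_j)\le K\,\E|\sigma_j\nabla f(X_j)|^2$ for every $j$ and every smooth Lipschitz $f$.
\end{enumerate}
\end{assumption}

For identically distributed summands, $\e=1/n$. Part (2) is invariant under linear maps. It implies exponential tails \cite[Section 4.4]{BGL}, and it extends to $f\in\cA$ by truncation. The KLS theorem \cite[Theorem 1.1]{BKL} states that (2) holds with a universal $K$ for every log-concave vector. We use that theorem only in the applications to log-concave laws. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $K$.

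We now define the approximation. Fix an integer $L\ge1$, and let $\kappa_k$ be the $k$th cumulant tensor of $S$. Put
\[
S_u=\sqrt u\,S+\sqrt{1-u}\,Z,\qquad 0\le u\le1.
\]
For a polynomial $F$ set
\begin{equation}\label{Lambda}
\Lambda_u[F]=\E\Big[\Big(\exp\Big\{\sum_{k=3}^{L+1}\frac{u^{k/2}}{k!}\ip{\kappa_k}{\nabla^k}\Big\}F\Big)(Z)\Big].
\end{equation}
The exponential series terminates. If the sum ran over all $k\ge3$, then \eqref{Lambda} would equal $\E F(S_u)$, by the usual relation between moments and cumulants. Let the vector field $w_u\in\cP_L^d$ solve the linear system
\begin{equation}\label{w}
\Lambda_u[w_u\,p]=\Lambda_u[x\,p-\nabla p]\qquad\text{for all }p\in\cP_L.
\end{equation}
Finally, define
\begin{equation}\label{Psi}
\begin{split}
G_u(x)&=\ip{x}{w_u(x)}-\dv w_u(x)-\tfrac12|w_u(x)|^2,\\
\Psi_L(x)&=\int_0^1\E\,G_u\big(\sqrt u\,x+\sqrt{1-u}\,Z\big)\,\frac{\dd u}{u},\qquad q_L=\gamma\,e^{\Psi_L}.
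\end{split}
\end{equation}

Suppose that $\Lambda_u[p^2]>0$ for all nonzero $p\in\cP_L$ and all $u\in[0,1]$. Then \eqref{w} has a unique solution, whose coefficients are smooth functions of $\sqrt u$ on $[0,1]$. Gaussian integration by parts gives $w_0=0$, so the integral in \eqref{Psi} converges. In this case we say that $q_L$ is \emph{well defined}. Clearly $\Psi_L\in\cP_{2L}$, and it depends only on $\kappa_3,\dots,\kappa_{L+1}$.

For $L=1$ we get $q_1=\gamma$. For $L\ge2$, the term of $w_u$ that is linear in $\kappa_3$ is $\frac12u^{3/2}\kappa_3[x\otimes x-I_d,\cdot]$. The corresponding term of $\Psi_L$ is
\[
\tfrac16\kappa_3[x,x,x]-\tfrac12\operatorname{tr}\kappa_3[x,\cdot,\cdot],
\]
which is the cubic exponent of \cite{Kat}.

\section{Main result and its proof}\label{sec:main}

\begin{theorem}\label{thm:main}
There is $C=C(K)$ with the following property. Suppose Assumption~\ref{ass} holds, $L\ge1$ and $CL\e\le1$. Then $q_L$ is well defined, $\int q_L\le1$, and
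\begin{equation}\label{main}
\Hel(\mu,q_L)\le\sqrt d\,(CL\e)^{L/2}.
\end{equation}
\end{theorem}

We make no attempt to optimize constants. Set
\[
c_0=10^{-7}K^{-3},\qquad N=\lfloor c_0/\e\rfloor .
\]
Taking $C$ large, we may assume that $N\ge L$.

\subsection{Polynomials of the sum}

Let $\E_j$ denote integration over $X_j$ alone, and put $D_j=1-\E_j$. For $I\subset\{1,\dots,n\}$ put
\[
D_I=\prod_{i\in I}D_i,\qquad R_I=\sum_{j\notin I}X_j.
\]
The Hoeffding components $F_T=D_T\prod_{j\notin T}\E_j\,F$ of a square integrable $F$ are orthogonal and sum to $F$. If $F$ is a polynomial of degree at most $k$ in the $X_j$, then $F_T=0$ for $|T|>k$. Hence
\begin{equation}\label{ES}
\sum_j\|D_jF\|^2\le k\|F\|^2 .
\end{equation}
Suppose that $F$ is of class $\cA$ in the variable $X_j$, with gradient $\nabla F$. Assumption~\ref{ass}(2), applied to $F$ and to $F-\ip{X_j}{\E_j\nabla F}$, gives
\begin{equation}\label{P}
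\|D_jF\|\le\sqrt K\,\|\sigma_j\nabla F\|,\qquad
\|D_jF-\ip{X_j}{\E_j\nabla F}\|\le\sqrt{K\e}\,\|D_j\nabla F\|.
\end{equation}

\begin{lemma}\label{lem:BM}
Let $|I|\le N$, $k\le N$ and $p\in\cP_k$. With $p$ and $\nabla p$ evaluated at $R_I$,
\[
\|\nabla p\|\le2\sqrt k\,\|p\|,\qquad \|D_jp\|\le\tfrac12\|p\|\quad(j\notin I).
\]
The same bounds hold for tensor-valued polynomials.
\end{lemma}

\begin{proof}
For $j\notin I$ we have $\|\sigma_j\E_j\nabla p\|=\|\ip{X_j}{\E_j\nabla p}\|$. So \eqref{P} gives
\[
\|\sigma_j\nabla p\|\le\|\sigma_j\E_j\nabla p\|+\sqrt\e\,\|D_j\nabla p\|\le\|D_jp\|+2\sqrt{K\e}\,\|D_j\nabla p\|.
\]
Take the $\ell^2$ norm over $j\notin I$. Since $\sum_{j\notin I}\Sigma_j\succeq\frac12I_d$, \eqref{ES} yields
\[
2^{-1/2}\|\nabla p\|\le\sqrt k\,\|p\|+2\sqrt{K\e k}\,\|\nabla p\|.
\]
As $2\sqrt{K\e k}\le1/5$, the first bound follows. The second follows from the first and \eqref{P}. For tensors, sum over the components.
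\end{proof}

Let $\varphi_j$ be the cumulant generating function of $X_j$. The Appell polynomials $A^j_m$ take values in symmetric tensors and are defined by
\begin{equation}\label{Appell}
e^{\ip\tau x-\varphi_j(\tau)}=\sum_{m\ge0}\frac1{m!}\ip{\tau^{\otimes m}}{A_m^j(x)} .
\end{equation}
Thus $A_1^j(x)=x$, and $\E A_m^j(X_j)=0$ for $m\ge1$. The next lemma is proved in Appendix~\ref{app}. Closely related estimates appear in the proofs of the KLS theorem \cite{BKL,SZ}.

\begin{lemma}\label{lem:App}
\begin{enumerate}
\item For a tensor $T$ of order $m$, $\ \|\ip T{A^j_m(X_j)}\|\le m!\,K^{m/2}|\sigma_j^{\otimes m}T|$.
\item For $h\in\cP_k^d$ there is $\tilde h_j\in\cP_k$ such that, for all $x,y\in\R^d$,
\[
\sum_{m=0}^k\frac1{m!}\ip{\E\nabla^mh(y+X_j)}{A^j_{m+1}(x)}=\ip x{h(y+x)}-\tilde h_j(y+x).
\]
\item For tensors $T,T'$ of orders $a,b\ge1$, and $k=a+b$,
\[
|\ip{\kappa_k}{T\otimes T'}|\le a!\,b!\,\e^{-1}(4K\e)^{k/2}\,|T|\,|T'|.
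\]
In particular, $|\kappa_k|\le\sqrt d\,k!\,\e^{-1}(4K\e)^{k/2}$.
\end{enumerate}
\end{lemma}

\subsection{Functions orthogonal to polynomials}

If $S$ has a smooth density $f$, then $\E\nabla g(S)=-\E[g\,\nabla\log f](S)$. The next result therefore says, in dual form, that the score is close to $\cP_L^d$. It does not require a density, and the dimension does not appear in it.

\begin{proposition}\label{prop:key}
Suppose Assumption~\ref{ass} holds, $N\ge1$ and $0\le L\le N$. Put $\vartheta=608K\sqrt\e$. If $g\in\cA$ satisfies $\E[g(S)p(S)]=0$ for all $p\in\cP_L$, then
\[
|\E\nabla g(S)|\le16\,\vartheta^L\sqrt{(L+1)!}\;\|g(S)\|+2^{-N}\|\nabla g(S)\|.
\]
\end{proposition}

\begin{proof}
Write $g$ and $\nabla g$ for $g(S)$ and $\nabla g(S)$. Let $\Pi_{I,k}$ be the orthogonal projection onto $\{p(R_I):p\in\cP_k\}$, acting on the variables $(X_j)_{j\notin I}$ while the variables $X_I=(X_i)_{i\in I}$ are held fixed. For $i\in I$ it commutes with $\E_i$, with $D_i$, and with differentiation in $X_i$. So $P_{I,k}=D_I\Pi_{I,k}$ is an orthogonal projection. Define
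\[
\alpha(r,k)^2=r!\,k!\sum_{|I|=r}\|P_{I,k}\nabla g\|^2,\qquad
\beta(r,k)^2=r!\,k!\sum_{|I|=r}\|P_{I,k}\,g\|^2 .
\]
Then $\alpha(0,0)=|\E\nabla g|$, and by hypothesis $\beta(0,k)=0$ for $k\le L$.

The range of $P_{I,k}$ involves only Hoeffding components with $T\supset I$ and $|T|\le r+k$. A given such $T$ contains at most $\binom{r+k}r$ sets $I$. Therefore
\begin{equation}\label{apriori}
\alpha(r,k)\le\sqrt{(r+k)!}\,\|\nabla g\|,\qquad\beta(r,k)\le\sqrt{(r+k)!}\,\|g\|.
\end{equation}

\emph{Step 1.} We show that, for $r\ge1$ and $r+k\le N$,
\begin{equation}\label{rec1}
\beta(r,k)\le2\sqrt K\,\big(\alpha(r-1,k)+\sqrt\e\,\alpha(r,k)\big).
\end{equation}
Let $|I|=r$, $i\in I$, $J=I\setminus\{i\}$ and $F=\sigma_iD_J\nabla g$. By \eqref{P} in the variable $X_i$,
\begin{equation}\label{s1}
\|P_{I,k}\,g\|\le\sqrt K\,\|\Pi_{I,k}F\|\le\sqrt K\,\big(\|\E_i\Pi_{I,k}F\|+\|D_i\Pi_{I,k}F\|\big).
\end{equation}

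Condition on $X_J$. Then $\E_i\Pi_{I,k}F=q(R_I)$ for some $q\in\cP_k^d$. The map $p\mapsto\E p(\cdot+X_i)$ preserves leading terms, so it is a bijection of $\cP_k^d$. Hence there is $p\in\cP_k^d$ with
\[
q(R_I)=\E_ip(R_J)=p(R_J)-D_ip(R_J).
\]
By Lemma~\ref{lem:BM}, $\|p\|\le2\|q\|$ and $\|D_ip\|\le\|q\|$. Also, $D_ip(R_J)$ lies in the range of $D_i\Pi_{I,k}$. Thus
\[
\|q\|^2=\E\ip pF-\E\ip{D_ip}F\le\|q\|\,\big(2\|\Pi_{J,k}F\|+\|D_i\Pi_{I,k}F\|\big).
\]
Cancel $\|q\|$, take the $L^2$ norm in $X_J$, and substitute in \eqref{s1}:
\[
\|P_{I,k}\,g\|\le2\sqrt K\,\big(\|\sigma_iP_{J,k}\nabla g\|+\sqrt\e\,\|P_{I,k}\nabla g\|\big).
\]
Now take the $\ell^2$ norm over all pairs $(I,i)$, use $\sum_{i\notin J}\Sigma_i\preceq I_d$, and multiply by $\sqrt{(r-1)!\,k!}$. This gives \eqref{rec1}.

\emph{Step 2.} We show that, for $r+k<N$,
\begin{equation}\label{rec2}
\alpha(r,k)\le8\beta(r,k+1)+9\sqrt{K\e}\,\alpha(r+1,k).
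\end{equation}
Fix $I$ with $|I|=r$ and condition on $X_I$. Then $G=D_Ig$ is a function of class $\cA$ of $R=R_I$, with $\nabla G=D_I\nabla g$. Write $\Pi_{I,k}\nabla G=h(R)$, where $h\in\cP_k^d$. For $j\notin I$ put $\Pi_j=\Pi_{I\cup\{j\},k}$ and
\[
U_j=\sum_{m=0}^k\frac1{m!}\ip{\E_j\nabla^mh}{A^j_{m+1}(X_j)}=\ip{\E_jh}{X_j}+U_j',
\]
where $U_j'$ collects the terms with $m\ge1$. By Lemma~\ref{lem:App}(1), and Lemma~\ref{lem:BM} applied to $\sigma_jh$,
\[
\|U_j'\|\le\sqrt K\sum_{m\ge1}(m+1)\big(2\sqrt{K\e k}\big)^m\|\sigma_jh\|\le\eta\,\|\sigma_jh\|,\qquad\eta:=6K\sqrt{c_0}\le1.
\]
In particular $\sum_j\|U_j\|^2\le4\|h\|^2$.

By Lemma~\ref{lem:App}(2),
\[
B:=\sum_{j\notin I}U_j=\ip R{h(R)}-\sum_{j\notin I}\tilde h_j(R)
\]
is a polynomial of degree at most $k+1$ in $R$ alone. Since $\E_jU_j=0$, we have $\|B\|^2=\sum_j\E[U_jD_jB]$. Together with \eqref{ES} this gives
\[
\|B\|\le2\sqrt{k+1}\,\|h\|.
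\]

Let $Q_j=D_jG-\ip{X_j}{\E_j\nabla G}$. Splitting $h=\E_jh+D_jh$, we obtain the identity
\begin{equation}\label{ident}
\E\ip{\Sigma_jh}{\nabla G}=\E[U_jG]-\E[U_j'G]-\E\big[\ip{\E_jh}{X_j}Q_j\big]+\E\ip{\Sigma_jD_jh}{\nabla G}.
\end{equation}
The variables $U_j'$, $\ip{\E_jh}{X_j}$ and $D_jh$ lie in the range of $D_j\Pi_j$. Moreover, \eqref{P} applied to $\Pi_jG$ gives $\|\Pi_jQ_j\|\le\sqrt{K\e}\,\|D_j\Pi_j\nabla G\|$. So the last three terms in \eqref{ident} contribute at most
\[
\|\sigma_jh\|\,\big(\eta\|D_j\Pi_jG\|+2\sqrt{K\e}\,\|D_j\Pi_j\nabla G\|\big).
\]
Sum \eqref{ident} over $j\notin I$. The left side becomes $\sum_{j\notin I}\|\sigma_jh\|^2\ge\frac12\|h\|^2$. By Cauchy--Schwarz,
\[
\|h\|\le4\sqrt{k+1}\,\|\Pi_{I,k+1}G\|+2\eta\Big(\sum_{j\notin I}\|D_j\Pi_jG\|^2\Big)^{1/2}+4\sqrt{K\e}\Big(\sum_{j\notin I}\|D_j\Pi_j\nabla G\|^2\Big)^{1/2}.
\]
Take the $L^2$ norm in $X_I$ and the $\ell^2$ norm over $I$. Each set of size $r+1$ occurs $r+1$ times as $I\cup\{j\}$. Multiplying by $\sqrt{r!\,k!}$, we get
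\[
\alpha(r,k)\le4\beta(r,k+1)+2\eta\,\beta(r+1,k)+4\sqrt{K\e}\,\alpha(r+1,k).
\]
Bound $\beta(r+1,k)$ by \eqref{rec1}. Since $4\eta\sqrt K\le\frac12$, the resulting multiple of $\alpha(r,k)$ can be moved to the left, and \eqref{rec2} follows.

\emph{Step 3.} Put $\lambda=32\sqrt K$ and $a_\ell=\max_{r+k=\ell}\lambda^{-r}\alpha(r,k)$. First let $\ell=r+k<L$. In \eqref{rec2}, the term $\beta(r,k+1)$ vanishes if $r=0$, and is bounded by \eqref{rec1} if $r\ge1$. Hence
\[
a_\ell\le\tfrac12a_\ell+(16+9\lambda)\sqrt{K\e}\,a_{\ell+1},\qquad\text{so}\qquad a_\ell\le\vartheta a_{\ell+1}.
\]
For $L\le\ell<N$, \eqref{rec2} and \eqref{apriori} give $a_\ell\le8\sqrt{(\ell+1)!}\,\|g\|+\vartheta a_{\ell+1}$. Also $a_N\le\sqrt{N!}\,\|\nabla g\|$. Iterating,
\[
|\E\nabla g|=a_0\le8\sum_{\ell=L}^{N-1}\vartheta^\ell\sqrt{(\ell+1)!}\,\|g\|+\vartheta^N\sqrt{N!}\,\|\nabla g\|.
\]
The choice of $c_0$ ensures that $\vartheta\sqrt{N+1}\le\frac12$, and the proposition follows.
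\end{proof}

\subsection{Adding a small Gaussian noise}

The next lemma takes the place of a Cram\'er-type condition. It is a quantitative form, with explicit dependence on $d$, of an absolute continuity principle of De Philippis and Rindler \cite{DPR}; see also \cite{BW}. Our proof uses the stopping argument behind Burkholder's weak type inequality \cite{Bur}.

\begin{lemma}\label{lem:noise}
Let $\mu_u$ be the law of $S_u$. For $0<t<1$,
\[
\|\mu-\mu_{1-t}\|_1\le C\big(d\,2^{-N}+\sqrt{dt}\,\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:key} with $L=0$ to $g-\E g(S)$. This gives $|\E\partial_ig|\le16\|g\|+2^{-N}\|\nabla g\|$ for all $g\in\cA$. By the Hahn--Banach theorem, applied for each $i$, there are a vector field $b$ and a matrix field $m$ such that
\[
\E\nabla g(S)=\E[(bg+m\nabla g)(S)],\qquad\|b(S)\|\le16\sqrt d,\qquad\|m(S)\|\le2^{-N}\sqrt d.
\]
Let $\gamma_s$ be the $\mathcal N(0,sI_d)$ density. Put $p_s=\mu*\gamma_s$, $B_s=(b\mu)*\gamma_s$ and $M_s=(m\mu)*\gamma_s$. The choice $g=\gamma_s(x-\cdot)$ gives $\nabla p_s=\dv M_s-B_s$, with the divergence taken by rows. Hence
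\begin{equation}\label{grad}
|\nabla p_s|^2\le2d\,|\nabla M_s|^2+2|B_s|^2 .
\end{equation}

Let $T=t/2$, fix $0<T'<T$, and let $W$ be a Brownian motion started at $x$. On $[0,T']$ the processes
\[
\xi_s=p_{T-s}(W_s),\qquad\zeta_s=\big(\sqrt d\,M_{T-s}(W_s),\ \sqrt T\,B_{T-s}(W_s)\big)
\]
are bounded continuous martingales. Put $A(x)=\E_x|\zeta_{T'}|$. Then
\[
\int A(x)\,\dd x\le d\,2^{-N}+16\sqrt{dT}.
\]
We claim that
\begin{equation}\label{weak}
\mathbb P_x\{|\xi_{T'}-\xi_0|\ge y\}\le3A(x)/y,\qquad y>0.
\end{equation}
This is trivial if $y\le|\zeta_0|$, because $|\zeta_0|\le A(x)$. Otherwise let $\theta$ be the minimum of $T'$ and the first time at which $|\zeta|=y$. Doob's inequality gives $\mathbb P_x\{\theta<T'\}\le A(x)/y$. Next use \eqref{grad}, the It\^o isometry for $\xi$ and for the first component of $\zeta$, and the submartingale property of the squared norm of the second component. They give
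\[
\E_x(\xi_\theta-\xi_0)^2\le2\E_x|\zeta_\theta|^2\le2yA(x).
\]
Chebyshev's inequality now proves \eqref{weak}.

Since $\xi$ is a nonnegative martingale,
\[
\E_x|\xi_{T'}-\xi_0|=2\E_x(\xi_0-\xi_{T'})_+\le2\int_0^{\xi_0}\Big(\frac{3A(x)}y\Big)^{1/2}\dd y\le7\sqrt{A(x)\,p_T(x)}.
\]
Integrating in $x$, we obtain
\[
\|p_{T-T'}-p_{T+T'}\|_1\le\iint\gamma_{T'}(z-x)\,|p_{T-T'}(z)-p_T(x)|\,\dd x\,\dd z\le7\Big(\int A\Big)^{1/2}.
\]
Let $T'\uparrow T$. By weak lower semicontinuity, the same bound holds for $\|\mu-p_t\|_1$. Finally, conditioning on $S$ and comparing two Gaussian laws gives
\[
\|p_t-\mu_{1-t}\|_1\le\min\big\{2,\ t^{-1/2}(1-\sqrt{1-t})\,\E|S|\big\}\le2(dt)^{1/4}.\qedhere
\]
\end{proof}

\subsection{Approximation of the score}

Put
\[
\delta=(C_1L\e)^{L/2}.
\]
We first take $C_1=C_1(K)$ large, and then assume that $L\e$ is small in terms of $K$ and $C_1$. Since $\delta\ge\exp\{-1/(2eC_1\e)\}$ for every $L$, we can arrange that
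\begin{equation}\label{delta}
\delta\le c,\qquad L\le\delta^{-1},\qquad2^{-N}\le\delta^{12},
\end{equation}
with $c$ as small as needed.

For $u>0$, split $\sqrt{1-u}\,Z$ into $\lceil1/(u\e)\rceil$ i.i.d.\ Gaussian summands. This shows that $S_u$ satisfies Assumption~\ref{ass} with the same $K$ and with $u\e$ in place of $\e$. In particular Lemma~\ref{lem:BM} applies to $S_u$, and likewise to $S_0=Z$. Write $\|F\|_u=\|F(S_u)\|$. This is a norm on $\cP_L$. Indeed, if $\|p\|_u=0$, then by Lemma~\ref{lem:BM} all derivatives of $p$ vanish at $S_u$ almost surely, so $p=0$.

\begin{lemma}\label{lem:compare}
Suppose that $t=0$, or that $t=\delta^8$ and $d\le\delta^{-2}$. Let $u\in[0,1]$ and $u'=(1-t)u$. Then, for all $p,q\in\cP_L$,
\[
\big|\Lambda_u[pq]-\E(pq)(S_{u'})\big|\le\frac{u\delta}L\,\|p\|_{u'}\|q\|_{u'}.
\]
\end{lemma}

\begin{proof}
Put $\mathcal K_k=\ip{\kappa_k}{\nabla^k}/k!$. For $F\in\cP_{2L}$ we have $\Lambda_u[F]=\E(e^{\mathcal D}F)(S_{u'})$, where
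\[
\mathcal D=\sum_{k=3}^{L+1}\big(u^{k/2}-u'^{\,k/2}\big)\mathcal K_k-\sum_{k=L+2}^{2L}u'^{\,k/2}\mathcal K_k .
\]
On $\cP_{2L}$ consider the seminorm
\[
\|F\|_*=\inf\Big\{\sum_i\|p_i\|_{u'}\|q_i\|_{u'}:\ F=\sum_ip_iq_i,\ \ p_i,q_i\in\cP_L\Big\}.
\]
It dominates $|\E F(S_{u'})|$. By the Leibniz rule,
\[
\mathcal K_k(pq)=\sum_{a+b=k}\frac{\ip{\kappa_k}{\nabla^ap\otimes\nabla^bq}}{a!\,b!}.
\]
Expand each numerator in the components of $\nabla^ap$, and use Cauchy--Schwarz and Lemmas~\ref{lem:BM} and~\ref{lem:App}(3). A term with $a,b\ge1$ then has seminorm at most
\[
\e^{-1}(16KL\e)^{k/2}\|p\|_{u'}\|q\|_{u'}.
\]
A term with $a=0$ or $b=0$ obeys this bound with an extra factor $\sqrt d$, and it vanishes if $k>L$. Since $0\le u^{k/2}-u'^{\,k/2}\le kut$, the operator norm of $\mathcal D$ with respect to $\|\cdot\|_*$ is at most
\[
u\big\{CLt\sqrt d+(CL\e)^{L/2}\big\}\le\frac{u\delta}{2L}.
\]
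The last inequality uses \eqref{delta} and the choice of $C_1$. Hence $e^{\mathcal D}-1$ has norm at most $u\delta/L$.
\end{proof}

The case $t=0$ shows that $q_L$ is well defined in every dimension.

\begin{lemma}\label{lem:score}
Let $d\le\delta^{-2}$, $t=\delta^8$, $0<u\le1$ and $u'=(1-t)u$. Let $f$ be the density of $S_{u'}$. Then
\[
\|w_u-\nabla\log(f/\gamma)\|_{u'}^2\le C\,u\,d\,\delta^2 .
\]
\end{lemma}

\begin{proof}
All norms and expectations refer to $S_{u'}$. Fix a coordinate $i$ and put $\rho=-\partial_i\log f$. Differentiating the Gaussian convolution gives
\[
\rho=\frac{\E[Z_i\mid S_{u'}]}{\sqrt{1-u'}},\qquad\nabla\rho=\frac{e_i-\Cov(Z\mid S_{u'})\,e_i}{1-u'}.
\]
The conditional moments of $Z$ given $S_{u'}=x$ grow polynomially in $x$, so $\rho\in\cA$. Bounding the conditional covariance by $\E[|Z|^2\mid S_{u'}]$ gives $\|\nabla\rho\|\le3d/t$.

Let $\hat\rho$ be the orthogonal projection of $\rho$ onto $\cP_L$. Integration by parts gives
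\begin{equation}\label{rhohat}
\E[\hat\rho\,p]=\E\,\partial_ip,\qquad p\in\cP_L.
\end{equation}
Taking $p=\hat\rho$ and using Lemma~\ref{lem:BM}, we get $\|\hat\rho\|\le2\sqrt L$ and $\|\nabla\hat\rho\|\le4L$.

The function $g=\rho-\hat\rho$ is orthogonal to $\cP_L$, and $\|g\|^2=\E[\rho g]=\E\,\partial_ig$. Apply Proposition~\ref{prop:key} to $S_{u'}$, with $u\e$ in place of $\e$. The corresponding integer $N'$ is at least $N\lfloor1/u\rfloor$, so $2^{-N'}\le2u\,2^{-N}$. Using $(L+1)!\le(2L)^L$ and \eqref{delta}, we find
\[
\|g\|^2\le\sqrt u\,\delta\,\|g\|+2u\,2^{-N}(3d/t+4L)\le\sqrt u\,\delta\,\|g\|+Cu\delta^2 .
\]
Thus $\|\rho-\hat\rho\|^2\le Cu\delta^2$.

Next let $s=x_i-w_{u,i}$. By \eqref{w}, $\Lambda_u[sp]=\Lambda_u[\partial_ip]$ for $p\in\cP_L$. Take $p=s-\hat\rho$. By \eqref{rhohat} and Lemmas~\ref{lem:compare} and~\ref{lem:BM},
\[
\tfrac12\|p\|^2\le\Lambda_u[p^2]=(\Lambda_u-\E)[\partial_ip]-(\Lambda_u-\E)[\hat\rho\,p]\le\frac{u\delta}L\cdot4\sqrt L\,\|p\|.
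\]
So $\|s-\hat\rho\|\le8u\delta$. The $i$th component of $w_u-\nabla\log(f/\gamma)$ equals $\rho-s$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{From the score to the density}

Let $Y$ be a random vector with finite moments of all orders, and with a density $f$ of finite entropy relative to $\gamma$. Let $f_u$ be the density of $Y_u=\sqrt u\,Y+\sqrt{1-u}\,Z$, and put $v_u=\nabla\log(f_u/\gamma)$. De Bruijn's identity \cite[Section 5.2]{BGL} states that
\[
\int f\log\frac f\gamma=\int_0^1\E|v_u(Y_u)|^2\,\frac{\dd u}{2u}.
\]
Integration by parts gives $\E G_u(Y_u)=\E\big[\ip{w_u}{v_u}-\frac12|w_u|^2\big](Y_u)$. Subtracting $\E\Psi_L(Y)$, as given by \eqref{Psi}, we obtain
\begin{equation}\label{elbo}
\int f\log\frac f{q_L}=\int_0^1\E\,|v_u-w_u|^2(Y_u)\,\frac{\dd u}{2u}\ \ge0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have already seen that $q_L$ is well defined. Take $f$ in \eqref{elbo} to be the normalized restriction of $q_L$ to a ball. This shows that the integral of $q_L$ over every ball is at most one, so $\int q_L\le1$.

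If $d>\delta^{-2}$, then trivially $\Hel(\mu,q_L)\le\sqrt2\le2\sqrt d\,\delta$. Otherwise let $t=\delta^8$ and take $Y=S_{1-t}$ in \eqref{elbo}. Then $Y_u$ has the law of $S_{(1-t)u}$. The inequality $2(1-\sqrt z)\le-\log z$ and Lemma~\ref{lem:score} give
\[
\Hel(\mu_{1-t},q_L)^2\le2-2\int\sqrt{fq_L}\le\int f\log\frac f{q_L}\le Cd\,\delta^2 .
\]
By Lemma~\ref{lem:noise} and \eqref{delta}, $\Hel(\mu,\mu_{1-t})^2\le C\sqrt d\,\delta^2$. The triangle inequality gives $\Hel(\mu,q_L)\le C\sqrt d\,\delta$. Since $L\ge1$, the prefactor can be absorbed by enlarging the constant in \eqref{main}.
\end{proof}

\section{Consequences}\label{sec:cons}

In this section $\mathcal E_L=\sqrt d\,(CL\e)^{L/2}$ is the bound in \eqref{main}, and $CL\e\le1$.

\subsection{Local limit theorem with relative error}

\begin{corollary}\label{cor:LLT}
Under Assumption~\ref{ass}, write $\mu=f\,\dd x+\mu_{\rm sing}$ for the Lebesgue decomposition. The singular part has mass at most $\mathcal E_L^2$. For $0<\theta\le1$,
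\[
\Big|\frac{\gamma(x)\,e^{\Psi_L(x)}}{f(x)}-1\Big|\le\theta
\]
outside a set of $\mu$-measure at most $9\mathcal E_L^2/\theta^2$.
\end{corollary}

\begin{proof}
We have $\Hel(\mu,q_L)^2=\int(\sqrt f-\sqrt{q_L})^2+\mu_{\rm sing}(\R^d)$. If $|z-1|>\theta$, then $|\sqrt z-1|>\theta/3$. Apply Markov's inequality.
\end{proof}

For i.i.d.\ summands and fixed $L$, the relative error thus tends to zero in probability whenever $d=o(n^L)$. For large $n$, the choice $L=\lfloor n/(e^2C)\rfloor$ gives $\mathcal E_L\le\sqrt d\,e^{-L}$. So there is $c>0$ such that, for all $d\le e^{cn}$, the relative error is at most $e^{-cn}$ outside a set of probability $e^{-cn}$.

\subsection{Saddlepoint formula for log-concave laws}

Let $\rho_n$ be the density of the average of $n$ independent copies of a vector $X$ with a log-concave density. Let $\varphi$ be the cumulant generating function of $X$. For $\tau$ in the interior of its domain put
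\[
a=\nabla\varphi(\tau),\qquad H=\nabla^2\varphi(\tau),\qquad\varphi^*(a)=\ip\tau a-\varphi(\tau).
\]
Let $\Psi_{L,\tau}$ be the polynomial \eqref{Psi} built from $\kappa_k=n^{1-k/2}(H^{-1/2})^{\otimes k}\nabla^k\varphi(\tau)$. With $x=\sqrt n\,H^{-1/2}(y-a)$, set
\[
\hat\rho_n(y)=\frac{(n/2\pi)^{d/2}}{\sqrt{\det H}}\exp\Big\{-n\varphi^*(a)-n\ip\tau{y-a}-\tfrac12|x|^2+\Psi_{L,\tau}(x)\Big\}.
\]

\begin{corollary}\label{cor:SPA}
There is a universal constant $C$ such that the following holds for all $X$, $\tau$, $d$, $1\le L\le n/C$ and $0<\theta\le1$. One has $|\hat\rho_n(y)/\rho_n(y)-1|\le\theta$ outside a set whose probability under the $\tau$-tilted law of the average is at most $9\theta^{-2}d\,(CL/n)^L$.
\end{corollary}

\begin{proof}
The tilted summands are log-concave. By the KLS theorem, after centering and normalization they satisfy Assumption~\ref{ass} with $\e=1/n$ and a universal $K$. Their average has density $\rho_n(y)\exp\{n\varphi^*(a)+n\ip\tau{y-a}\}$. Apply Corollary~\ref{cor:LLT}.
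\end{proof}

Since $\tau$ is unrestricted, the formula applies arbitrarily far in the tails of $\rho_n$.

\subsection{Moment matching and other summands}

\begin{corollary}\label{cor:match}
Let $\mu$ and $\mu'$ be the laws of two sums that satisfy Assumption~\ref{ass} with the same $K$ and $\e$. If their moments agree up to order $L+1$, then
\[
\|\mu-\mu'\|_1\le2\Hel(\mu,\mu')\le4\sqrt d\,(CL\e)^{L/2}.
\]
\end{corollary}

\begin{proof}
Both laws have the same $q_L$.
\end{proof}

If the first $L+1$ moments are Gaussian, then $q_L=\gamma$. The rate $\sqrt d\,n^{-L/2}$ of \cite{Fat} then holds in total variation, with no smoothing.

\begin{remark}
The matrices $\Sigma_j$ may be singular. For example, Theorem~\ref{thm:main} covers regression scores $\sum_j\xi_ja_j$, where the $\xi_j$ are independent standardized scalars with Poincar\'e constant at most $K$ and $\sum_ja_ja_j^\top=I_d$. Here $\e=\max_j|a_j|^2$ is the maximal leverage.

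Mixtures of log-concave laws with covariances between $b_1I_d$ and $b_2I_d$, as considered in \cite{Kat}, can also be treated. Given the mixture labels, the normalized sum satisfies Assumption~\ref{ass} with $\e=b_2/(b_1n)$. Since $\Hel^2$ is jointly convex, the corresponding mixture of affine images of the functions $q_L$ obeys \eqref{main}.
\end{remark}

\section{Sharpness}\label{sec:sharp}

In this section $S=n^{-1/2}(Y_1+\dots+Y_n)$, where the $Y_j$ are i.i.d.\ and isotropic.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item There is a universal $c>0$ with the following property. For all $d\ge1$ and $1\le L\le n$, there are two laws of $Y_1$, with Poincar\'e constant at most $6$ and equal moments up to order $L+1$, for which the laws $\mu^\pm$ of $S$ satisfy
\[
\Hel(\mu^+,\mu^-)\ge\tfrac12\min\big\{1,\ \sqrt d\,(cL/n)^{L/2}\big\}.
\]
If $c$ is allowed to depend on $L$, both laws can be taken log-concave.
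\item There is a law of $Y_1$ with Poincar\'e constant at most $4$ for which the singular part of $\mu$ has mass at least $1-\exp(-d\,2^{-n})$.
\item For every $r$ there are $\theta,d_0>0$ such that, for each $d\ge d_0$, there is a log-concave law of $Y_1$ with the following properties. Its moments up to order $r$ are those of $\gamma$. Whenever $d\ge32n^2\log(2n)$, the density $f$ of $S$ satisfies $f(0)\ge\frac12(1+\theta)^n\gamma(0)$.
\end{enumerate}
\end{theorem}

Any approximation determined by the first $L+1$ cumulants is the same for $\mu^+$ and $\mu^-$. By (1), it therefore misses one of them by at least half of the stated amount.

\begin{proof}
(1) First let $d=1$. Put $m=L+2$, and let $\ell_m$ be the Legendre polynomial, so that $|\ell_m|\le1$ on $[-1,1]$. Consider the densities
\[
p_\pm(x)=\tfrac12e^{-|x|}\pm\tfrac14e^{-m}\ell_m(x/m)\,\mathbf 1_{\{|x|\le m\}}.
\]
Their moments up to order $m-1$ are those of the Laplace density $\frac12e^{-|x|}$, and their ratios to it lie in $[\frac12,\frac32]$. The Laplace law has variance $2$ and Poincar\'e constant $4$. So, after rescaling to unit variance, both laws have Poincar\'e constant at most $6$.

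We have
\[
\int_{-1}^1x^m\ell_m(x)\,\dd x=\frac{2^{m+1}(m!)^2}{(2m+1)!}\ge\frac{2^{1-m}}{2m+1},
\]
so the $m$th moments of $p_\pm$ differ by at least $(cm)^m$. The $m$th moments of $\mu^\pm$ therefore differ by at least $(cm)^mn^{-L/2}$. Since $m\le3n$, Bernstein's inequality gives $\int x^{2m}\,\dd\mu^\pm\le(Cm)^m$. By Cauchy--Schwarz,
\[
(cm)^mn^{-L/2}\le\Hel(\mu^+,\mu^-)\Big(2\int x^{2m}\,\dd(\mu^++\mu^-)\Big)^{1/2}.
\]
Hence $h:=\Hel(\mu^+,\mu^-)\ge(cL/n)^{L/2}$.

For general $d$ take products. This preserves the Poincar\'e constant and the equality of moments. The squared distance becomes $2-2(1-h^2/2)^d\ge\frac14\min\{1,dh^2\}$. For log-concave examples, use instead $p_\pm=\gamma\pm\theta\chi^{(m)}$, where $\chi$ is a smooth bump function and $\theta=\theta(L)$ is small.

(2) Let the coordinates of $Y_1$ be independent, each with law $\nu=\frac12\delta_0+\frac14e^{-|x|}\dd x$. This law has variance one. The Hardy inequality $\int_0^\infty(g-g(0))^2e^{-x}\dd x\le4\int_0^\infty g'^2e^{-x}\dd x$ gives $\Var_\nu g\le4\int g'^2\,\dd\nu$. The coordinates of $S$ vanish independently, each with probability $2^{-n}$. So $S$ lies in a coordinate hyperplane with probability $1-(1-2^{-n})^d$.

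(3) We may assume $r\ge2$. Put $y(x)=(|x|^2-d)/\sqrt d$. Fix a smooth function $h_0$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, and a smooth bump $\chi\ge0$ supported in $[-1,1]$. Choose a univariate polynomial $p$ of degree at most $r$ such that $h=h_0+\chi p$ satisfies
\[
\E\big[h(y(Z))\,y(Z)^i\big]=0,\qquad0\le i\le r.
\]
As $d\to\infty$, $y(Z)$ converges to $\mathcal N(0,2)$ together with all its moments. The matrix of this linear system thus has a positive definite limit. So, for $d\ge d_0$, $p$ exists and $h$ is bounded in $C^2$ uniformly in $d$.

The first two derivatives of $x\mapsto h(y(x))$ are then uniformly bounded in operator norm, because they are supported where $|x|^2\le2d$. Hence $\gamma(x)(1+\theta h(y(x)))$ is a log-concave probability density for some $\theta=\theta(r)>0$. Averaging over rotations shows that its moments up to order $r$ are Gaussian.

Let $Z_1,\dots,Z_n$ be independent standard Gaussian vectors with average $\bar Z$. Then
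\[
\frac{f(0)}{\gamma(0)}=\E\prod_{j=1}^n\big(1+\theta h(y(Z_j-\bar Z))\big).
\]
Each $|Z_j-\bar Z|^2$ is distributed as $(1-1/n)\chi^2_d$. Since $d\ge16n^2$,
\[
\mathbb P\{y(Z_j-\bar Z)>-1\}\le\mathbb P\Big\{\chi_d^2>d+\frac d{2n}\Big\}\le e^{-d/(32n^2)}\le\frac1{2n}.
\]
So with probability at least $\frac12$ every factor equals $1+\theta$.
\end{proof}

\appendix

\section{Auxiliary results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:App}]
We drop the index $j$ until the last step.

(1) Symmetrizing $T$ leaves the left side unchanged and does not increase the right side, so let $T$ be symmetric. By \eqref{Appell}, the derivative of $\ip T{A_m}$ in a direction $v$ is $m\ip{T[v,\cdot]}{A_{m-1}}$. For $m\ge1$ the variable $\ip T{A_m(X)}$ is centered. Assumption~\ref{ass}(2) therefore gives
\[
\|\ip T{A_m(X)}\|^2\le Km^2\sum_{i=1}^d\|\ip{T[\sigma e_i,\cdot]}{A_{m-1}(X)}\|^2,
\]
and the claim follows by induction on $m$.

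(2) First let $h(y)=ve^{\ip\tau y}$ with $\tau$ small, and sum over all $m\ge0$. By \eqref{Appell}, the left side equals
\[
e^{\ip\tau y+\varphi(\tau)}\,\big\langle v,\nabla_\tau e^{\ip\tau x-\varphi(\tau)}\big\rangle=\ip v{x-\nabla\varphi(\tau)}\,e^{\ip\tau{y+x}}.
\]
Comparing Taylor coefficients in $\tau$ proves the identity for polynomial $h$, with $\tilde h=\sum_i(\partial_i\varphi)(\nabla)h_i$. This constant coefficient operator does not raise the degree.

(3) We may assume that $T$ and $T'$ are symmetric. Let $M_{ab}=\E[A_a(X)\otimes A_b(X)]/(a!\,b!)$, viewed as a linear map from tensors of order $b$ to tensors of order $a$. By (1), $M_{ab}=\sigma^{\otimes a}\tilde M_{ab}\,\sigma^{\otimes b}$, where $\tilde M_{ab}$ has operator norm at most $K^{(a+b)/2}$. Multiplying two copies of \eqref{Appell} and taking expectations gives the power series identity
\[
\varphi(\tau+\tau')-\varphi(\tau)-\varphi(\tau')=\log\Big(1+\sum_{a,b\ge1}\ip{\tau^{\otimes a}}{M_{ab}\,\tau'^{\otimes b}}\Big).
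\]
Compare the terms of bidegree $(a,b)$. Since tensor powers span the symmetric tensors,
\[
\frac{\ip{\nabla^k\varphi(0)}{T\otimes T'}}{a!\,b!}=\sum_{m\ge1}\frac{(-1)^{m-1}}m\sum\big\langle T,(M_{a_1b_1}\otimes\dots\otimes M_{a_mb_m})T'\big\rangle .
\]
The inner sum runs over compositions of $a$ and of $b$ into $m$ positive parts. There are at most $2^k$ terms in all, and each is at most $K^{k/2}|\sigma^{\otimes a}T|\,|\sigma^{\otimes b}T'|$ in absolute value.

Now restore $j$ and sum, using $\kappa_k=\sum_j\nabla^k\varphi_j(0)$. By Assumption~\ref{ass}(1),
\[
\sum_j|\sigma_j^{\otimes a}T|^2\le\e^{a-1}|T|^2,
\]
and likewise for $T'$. Cauchy--Schwarz gives the stated bound. For the bound on $|\kappa_k|$, take $a=1$ and $T=e_i$, and sum the squares over $i$.
\end{proof}

\end{document}
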